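\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\epsilon}
\newcommand{\hel}{d_{\rm H}}
\newcommand{\Regret}{\mathsf{Regret}}
\newcommand{\mmse}{\mathsf{mmse}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calE}{\mathcal{E}}
\renewcommand{\hat}{\widehat}
\renewcommand{\tilde}{\widetilde}

\title{Regret--Hellinger bounds for arbitrary priors and\\ the minimax regret of the Gaussian NPMLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the normal means model, Chen and Wu recently bounded the regret of a misspecified Bayes rule in terms of the Hellinger distance $\eps$ between the marginal densities. Their bound is sharp for compactly supported priors. For subgaussian priors it contains a squared iterated logarithm, which also separates the best known regret of the nonparametric maximum likelihood estimator (NPMLE) from the minimax lower bound.

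We prove that the regularized regret is $O(\eps^2\log\frac1\eps(\log\log\frac1\eps)^2)$ for \emph{arbitrary} priors in any fixed dimension, replacing the cubic logarithm of Jiang and Zhang. We also find the exact order of the worst-case unregularized regret for every exponential tail class and every moment class of order $p>2$. In particular, the squared iterated logarithm is necessary for subgaussian priors.

Nevertheless, the NPMLE does not pay this factor. Using its optimality conditions, we show that for subgaussian priors on $\R^d$ the unconstrained, unregularized NPMLE has regret $O((\log n)^{d+1}/n)$, and we prove a matching lower bound for all procedures. In one dimension the minimax regret is therefore $\Theta((\log n)^2/n)$. The upper bound also holds in the compound decision problem.
\end{abstract}

\tableofcontents

\section{Introduction}

An empirical Bayes (EB) procedure learns a prior from many parallel observations and then acts as if that prior were correct \cite{Rob56}. Its cost is measured by the \emph{regret}, the amount by which its risk exceeds that of an oracle who knows the prior.

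We work in the normal means model $Y=\theta+Z$, with $\theta\sim G$ and $Z\sim N(0,I_d)$ independent. Let $\varphi$ be the standard normal density and $|\cdot|$ the Euclidean norm. The density of $Y$ is $f_G=G*\varphi$, and the Bayes rule is
\[
m_G(y):=\E_G[\theta\mid Y=y]=y+\frac{\nabla f_G(y)}{f_G(y)}.
\]
Write $\mmse(G)=\E_G|m_G(Y)-\theta|^2$ for its risk. Using another prior $H$ increases the risk by
\[
\Regret(H\|G):=\int|m_H-m_G|^2f_G .
\]
Likelihood methods control the Hellinger distance $\hel(f_G,f_H)=\|\sqrt{f_G}-\sqrt{f_H}\|_2$, so one wants to bound the regret by this distance. Throughout, $\eps\in(0,2]$ is an upper bound on $\hel(f_G,f_H)$ and
\[
L:=\log(100/\eps).
\]

The classical inequality of this kind, due to Jiang and Zhang \cite{JZ09}, concerns the regularized regret
\[
\Regret_\rho(H\|G):=\int\Big|\frac{\nabla f_H}{f_H\vee\rho}-\frac{\nabla f_G}{f_G\vee\rho}\Big|^2f_G .
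\]
For $d=1$ and the usual choice $\rho=\eps^{\Theta(1)}$, it gives $\Regret_\rho\lesssim\eps^2L^3$ for all priors. Saha and Guntuboyina \cite{SG20} extended it to $d>1$. Chen and Wu \cite{CW26} used polynomial approximation to obtain much better bounds for light-tailed priors on $\R$, without regularization. For compact support they found the sharp order $\eps^2L/\log L$. For tails of order $\exp(-|\theta|^\alpha)$ they proved the upper bounds
\begin{equation}\label{eq:CW}
\eps^2L^{2/\alpha}(\log L)^2\quad(\alpha\le2),\qquad\qquad \eps^2L\log L\quad(\alpha>2).
\end{equation}

The main application is to the NPMLE computed from $n$ observations. For subgaussian priors on $\R$, Polyanskiy and Wu \cite{PW21} showed that every procedure has worst-case regret $\Omega((\log n)^2/n)$. The upper bound for the NPMLE was $(\log n)^5/n$ in \cite{JZ09} and $(\log n)^3(\log\log n)^2/n$ in \cite{CW26}. Hundrieser and Manole \cite{HM26} then proved that the NPMLE attains the optimal squared Hellinger rate $(\log n)/n$, and Wang and Li \cite{WL26} obtained the optimal rate $(\log n)^d/n$ in dimension $d$. Combining their rate with \eqref{eq:CW}, Hundrieser and Manole reached the regret bound
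\begin{equation}\label{eq:HM}
\frac{(\log n)^2(\log\log n)^2}{n},
\end{equation}
which is the best we know of. They also showed that the support-constrained NPMLE has optimal regret for compactly supported priors. Since the Hellinger rate cannot be improved, the remaining gap seems to call for a better version of \eqref{eq:CW} at $\alpha=2$. We show that no such version exists, and we close the gap by another route.

\paragraph{Main contributions.}
\begin{itemize}
\item For arbitrary priors, we replace the factor $L^3$ of Jiang and Zhang by $L(\log L)^2$, and show that this is optimal.
\item We determine the worst-case unregularized regret for every tail exponent $\alpha$ and for moment classes. Both bounds in \eqref{eq:CW} lose a factor $(\log L)^2$, except at $\alpha=2$, where the bound is sharp. For $\alpha\ge2$ our constants do not depend on the dimension.
\item We prove that the minimax regret over subgaussian priors on $\R^d$ is of order $(\log n)^{d+1}/n$, and that the ordinary NPMLE attains it.
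\end{itemize}

\paragraph{Proof ideas.}
Chen and Wu reduce the problem to a Bernstein-type inequality in a weighted $L_2$ space. We keep their reduction but prove a \emph{pointwise} inequality. The difference $g=f_H-f_G$ is an entire function, and we estimate it off the real axis by the maximum principle. Each derivative of $g$ at $x$ then costs a factor $\lambda(x)$, a local frequency which is essentially a truncated Hilbert transform of a posterior mean. This frequency is of order $\sqrt L$ on average, but it reaches $\sqrt L\log L$ near a sharp corner of $\log(f_G+f_H)$. Similar local scales appear in the theory of exponential weights \cite{LL01}, and the logarithm is related to the one in the Markov inequality for the weight $e^{-|x|}$ \cite{NT86}. A two-point prior creates such a corner, and a perturbation oscillating there gives our lower bound.

To show that the NPMLE avoids this worst case, we integrate its first-order conditions against the nonnegative function $R^2-|\theta|^2$, where $R\asymp\sqrt{\log n}$. After an integration by parts, this bounds the regret by $R^2\hel^2$ plus an empirical process. The sampling noise is spread over space, so the empirical process depends only on an $L_p$ average of $\lambda$, in which the iterated logarithm disappears. The argument needs no entropy calculation.

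\section{Main results}

\subsection{Regret--Hellinger inequalities}

The first result makes no assumption on the priors.

\begin{theorem}\label{thm:universal}
There is an absolute constant $C$ such that, for any priors $G,H$ on $\R^d$ with $\hel(f_G,f_H)\le\eps$,
\begin{equation}\label{eq:universal}
\int\frac{|\nabla f_G-\nabla f_H|^2}{f_G+f_H}\le Cd\,\eps^2L(\log L)^2,
\end{equation}
and, for every $0<\rho\le1$,
\begin{equation}\label{eq:universal-rho}
\Regret_\rho(H\|G)\le C\eps^2\Big(dL(\log L)^2+\log\frac1\rho\Big).
\end{equation}
\end{theorem}

The factor $L(\log L)^2$ is optimal in \eqref{eq:universal}, and in \eqref{eq:universal-rho} whenever $\rho\le\eps$. This is shown in Appendix~\ref{app:lb} with $d=1$.

For the unregularized regret, consider the classes of priors on $\R^d$
\[
\calG_\alpha(\sigma)=\{G:\E_G\exp((|\theta|/\sigma)^\alpha)\le2\},\qquad
\calP_p(\sigma)=\{G:\E_G|\theta|^p\le\sigma^p\}.
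\]
Let $\calG_\infty(\sigma)$ consist of the priors supported on $\{|\theta|\le\sigma\}$. For a class $\calG$, set
\[
\omega(\eps;\calG)=\sup\{\Regret(H\|G):G,H\in\calG,\ \hel(f_G,f_H)\le\eps\}.
\]

\begin{theorem}\label{thm:modulus}
Fix $\sigma>0$. For all sufficiently small $\eps$,
\[
\omega(\eps;\calG_\alpha(\sigma))\asymp
\begin{cases}
\eps^2L/\log L, & 2<\alpha\le\infty,\\
\eps^2L(\log L)^2, & \alpha=2,\\
\eps^2L^{2/\alpha}, & 0<\alpha<2,
\end{cases}
\qquad\quad
\omega(\eps;\calP_p(\sigma))\asymp\eps^{2-4/p}\quad(p>2).
\]
The constants and the range of $\eps$ depend only on $d$ and the parameters of the class. For $\alpha\ge2$ they do not depend on $d$.
\end{theorem}

For $d=1$, the case $\alpha=\infty$ and the upper bound at $\alpha=2$ are due to \cite{CW26}. Our lower bounds for $\alpha<2$ and for $\calP_p(\sigma)$ use the two-point example of \cite[Appendix C]{CW26}, where the exponent is stated as $2-2/p$. Dimension-free comparisons of the KL and $\chi^2$ divergences with the Hellinger distance, for compactly supported priors, were recently proved by Lee and Ma \cite{LM26}.

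\subsection{Statistical applications}

Given $y_1,\dots,y_n$, let $\hat G$ be any measurable choice of the NPMLE \cite{KW56}, that is, a maximizer of $\sum_i\log f_H(y_i)$ over all priors $H$ on $\R^d$. The rule $m_{\hat G}$ can be applied to a new observation or to the sample itself, and we treat both uses.

\begin{theorem}[Minimax regret]\label{thm:minimax}
Fix $d\ge1$ and $\sigma>0$. Let $y_i=\theta_i+Z_i$ be independent draws from the model with prior $G$. There are constants $c,C>0$, depending only on $d$ and $\sigma$, such that the following hold.
\begin{enumerate}
\item[(a)] For all $n\ge2$ and $G\in\calG_2(\sigma)$,
\begin{equation}\label{eq:two-regrets}
\max\Big\{\E\,\Regret(\hat G\|G),\ \ \frac1n\sum_{i=1}^n\E|m_{\hat G}(y_i)-\theta_i|^2-\mmse(G)\Big\}\le C\,\frac{(\log n)^{d+1}}{n}.
\end{equation}
\item[(b)] For all large $n$, any function $\tilde m$ and any estimators $\tilde\theta_1,\dots,\tilde\theta_n$ computed from the sample, each of
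\[
\E\int|\tilde m-m_G|^2f_G\qquad\text{and}\qquad\frac1n\sum_{i=1}^n\E|\tilde\theta_i-\theta_i|^2-\mmse(G)
\]
is at least $c(\log n)^{d+1}/n$ for some $G\in\calG_2(\sigma)$.
\end{enumerate}
\end{theorem}

For $d=1$, part (a) removes the factor $(\log\log n)^2$ from \eqref{eq:HM}, and the lower bound is that of \cite{PW21}. We deduce part (a) from a result that allows the means to have different distributions.

\begin{theorem}[Compound setting]\label{thm:compound}
Fix $d\ge1$ and $A>0$, and let $n\ge2$. Let $\theta_i\sim G_i$ and $Z_i\sim N(0,I_d)$ be independent, with every $G_i$ supported on $\{|\theta|\le A\sqrt{\log n}\}$. Put $y_i=\theta_i+Z_i$ and $G=\frac1n\sum_iG_i$. Then \eqref{eq:two-regrets} holds with $C=C(d,A)$, and $\E\,\hel^2(f_{\hat G},f_G)\le C(\log n)^d/n$.
\end{theorem}

When the $G_i$ are point masses, $\mmse(G)$ is the risk of the best separable rule, so this is an additive oracle inequality for the compound decision problem. The Hellinger bound is a by-product of the proof; for identically distributed observations it is the rate of \cite{HM26,WL26}.

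We do not determine the minimax regret for tails heavier than subgaussian. We also leave open whether the \emph{unconstrained} NPMLE attains the faster rate that is possible for a fixed compact support.

\section{Arbitrary priors}\label{sec:universal}

We write $f_\mu=\mu*\varphi$ for any finite signed measure $\mu$, and set
\[
f=f_G+f_H,\qquad g=f_H-f_G,\qquad \delta=\int\frac{g^2}{f},\qquad\Delta=\int\frac{|\nabla g|^2}{f}.
\]
Then $\hel^2(f_G,f_H)\le\delta\le2\hel^2(f_G,f_H)$. Implicit constants in this section are absolute.

\subsection{A first reduction}

As in \cite[Section 3.1]{CW26}, we start from the identity
\begin{equation}\label{eq:identity}
\frac ua-\frac vb=\frac{2(u-v)}{a+b}-\Big(\frac ua+\frac vb\Big)\frac{a-b}{a+b},\qquad a,b>0.
\end{equation}

\begin{lemma}\label{lem:reduction}
For $0<\rho\le1$, we have $\Regret_\rho(H\|G)\lesssim\Delta+\delta\log(e/\rho)$. If $G$ and $H$ each give mass at least $1/2$ to $\{|\theta|\le r\}$, then
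\[
\Regret(H\|G)\lesssim\Delta+\int(1+r+|x|)^2\,\frac{g^2}{f}\,dx .
\]
\end{lemma}

\begin{proof}
Jensen's inequality gives the score bound of \cite[Lemma A.1]{JZ09}:
\begin{equation}\label{eq:score}
\Big|\frac{\nabla f_G(x)}{f_G(x)}\Big|^2\le2\log\E_G\big[e^{|\theta-x|^2/2}\mid Y=x\big]=2\log\frac{\varphi(0)}{f_G(x)}.
\end{equation}
Hence $|\nabla f_G/(f_G\vee\rho)|^2\le1+2\log(1/\rho)$, and likewise for $H$. Apply \eqref{eq:identity} with $u=\nabla f_H$, $v=\nabla f_G$, $a=f_H\vee\rho$ and $b=f_G\vee\rho$. Since $a+b\ge f$ and $|a-b|\le|g|$, the first claim follows. For the second, take $a=f_H$ and $b=f_G$. Both densities are at least $\frac12\varphi(0)e^{-(|x|+r)^2/2}$, so \eqref{eq:score} bounds both squared scores by $(|x|+r)^2+\log4$.
\end{proof}

\subsection{A pointwise Bernstein inequality}

Let $\calM q(x)=\sup_{r>0}\frac1{2r}\int_{x-r}^{x+r}|q|$ be the Hardy--Littlewood maximal function. It satisfies $\|\calM q\|_2\lesssim\|q\|_2$.

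\begin{lemma}\label{lem:pointwise}
Let $\nu\ne0$ be a finite positive measure on $\R$ and $\mu$ a real signed measure with $|\mu|\le\nu$. Put $f=f_\nu$, $g=f_\mu$ and $q=|g|/\sqrt f$. Let $R\ge2$, and suppose that $x$ satisfies
\begin{equation}\label{eq:regular}
f(x+t)\le e^{R^2}f(x)\qquad\text{for all }|t|\le R.
\end{equation}
Define
\begin{equation}\label{eq:lambda}
\lambda(x)=R+\int_{1/R}^R\Big(\log\frac{f(x+t)f(x-t)}{f(x)^2}+t^2\Big)\frac{dt}{t^2}.
\end{equation}
Then $R\le\lambda(x)\lesssim R\log R$, and for every $j\ge0$,
\[
\frac{|g^{(j)}(x)|}{\sqrt{f(x)}}\le C_j\,\lambda(x)^j\Big(\calM q(x)+e^{-R^2}\sqrt{f(x)}\Big),
\]
where $C_j$ depends only on $j$.
\end{lemma}

The lemma applies along any line in $\R^d$. Indeed, let $e$ be a unit vector and $x'\perp e$. Then $s\mapsto f_\nu(x'+se)$ is a one-dimensional mixture. Its mixing measure is the image under $\theta\mapsto e\cdot\theta$ of $\nu$ weighted by the $(d-1)$-dimensional Gaussian density at $x'-(\theta-(e\cdot\theta)e)$. The same weighting applies to $\mu$, so the relation $|\mu|\le\nu$ is preserved.

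\subsection{Proof of Theorem~\ref{thm:universal}}

We first show that, in the setting of Lemma~\ref{lem:pointwise},
\begin{equation}\label{eq:line}
\int_\R\frac{(g')^2}{f}\lesssim(R\log R)^2\Big(\int_\R\frac{g^2}{f}+e^{-R^2/2}\int_\R f\Big).
\end{equation}
The integral over the points satisfying \eqref{eq:regular} obeys this bound by the lemma and the maximal inequality. Let $S$ be the remaining set. Then
\[
\int_Sf\le e^{-R^2}\iint\max_{|t|\le R}\varphi(x+t-\theta)\,dx\,\nu(d\theta)\le2Re^{-R^2}\nu(\R).
\]
By Cauchy--Schwarz, $g'(x)^2/f(x)\le\int(x-\theta)^2\varphi(x-\theta)\nu(d\theta)$. A second application gives
\[
\int_S\frac{(g')^2}f\le\Big(3\nu(\R)\int_Sf\Big)^{1/2}\le\sqrt{6R}\,e^{-R^2/2}\nu(\R).
\]
Since $\nu(\R)=\int f$, this proves \eqref{eq:line}.

Now take $\nu=G+H$, $\mu=H-G$ and $R=2\sqrt L$. Apply \eqref{eq:line} on each line parallel to a coordinate axis, integrate over the lines, and sum over the $d$ axes. As $\delta\le2\eps^2$ and $e^{-R^2/2}\le\eps^2$, we obtain \eqref{eq:universal}. Lemma~\ref{lem:reduction} then gives \eqref{eq:universal-rho}. \qed

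\subsection{Proof of Lemma~\ref{lem:pointwise}}

Translate so that $x=0$. The function
\[
\Psi(t)=\log\frac{f(t)}{f(0)}+\frac{t^2}2=\log\int e^{t\theta}\,\frac{\varphi(\theta)\nu(d\theta)}{f(0)}
\]
is convex and vanishes at $0$. By \eqref{eq:regular}, $\Psi(\pm R)\le\frac32R^2$. Hence $\ell=\Psi'(0)$ and $B(t)=\Psi(t)-\ell t$ satisfy
\[
|\ell|\le\tfrac32R,\qquad0\le B(t)\le3R|t|\quad(|t|\le R).
\]
Moreover, $\lambda(0)=R+\int_{1/R\le|t|\le R}B(t)t^{-2}dt$. This gives the bounds on $\lambda$.

Set $a=\calM q(0)+e^{-R^2}\sqrt{f(0)}$ and consider the entire function
\[
h(z)=\frac{g(z)e^{-\ell z/2}}{a\sqrt{f(0)}}.
\]
Since $|\varphi(s+it)|=\varphi(s)e^{t^2/2}$, we have $|g(z)|\le e^{3R^2/2}f(0)$ for $|z|\le R$. Thus $|h|\le e^{4R^2}$ on this disc. For real $t$ we have $|h(t)|\le a^{-1}q(t)e^{B(t)/2}$, so
\[
\log^+|h(t)|\le b(t):=q(t)/a+B(t).
\]
The function $\log^+|h|$ is subharmonic. The maximum principle on the upper half-disc gives
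\begin{equation}\label{eq:maxprinciple}
\log^+|h(z)|\le\frac1\pi\int_{-R}^R\frac{\operatorname{Im}z}{|z-t|^2}\,b(t)\,dt+4R^2\cdot\frac2\pi\arg\frac{R+z}{R-z}.
\end{equation}
Indeed, both terms on the right are bounded, nonnegative and harmonic. The first equals $b$ on the open diameter, and the second equals $4R^2$ on the open arc. The lower half-disc is covered by the symmetry $|h(\bar z)|=|h(z)|$.

Let $r=1/\lambda(0)$, so that $r\le1/R\le R/4$, and average over the disc $|z|\le r$. The average of $|\operatorname{Im}z|/|z-t|^2$ is at most $2/r$ for every $t$, as one sees by integrating first in $\operatorname{Re}z$. It is at most $4r/t^2$ for $|t|>2r$. The argument in \eqref{eq:maxprinciple} is $O(r/R)$. Therefore
\[
\frac1{\pi r^2}\int_{|z|\le r}\log^+|h|\lesssim\int_{-R}^R\frac{r}{r^2+t^2}\,b(t)\,dt+rR .
\]
The right side is $O(1)$. The term $q/a$ contributes at most $\pi\calM q(0)/a\le\pi$. The term $B$ contributes at most $3\pi$ on $|t|\le1/R$, where $B\le3$, and at most $r\lambda(0)=1$ on the rest of the interval.

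By the sub-mean value property, $|h|\lesssim1$ on $|z|\le r/2$. Since $|\ell|r\le3/2$, it follows that $|g|\lesssim a\sqrt{f(0)}$ there. Cauchy's estimates finish the proof. \qed

\section{Priors with exponential tails or bounded moments}\label{sec:tails}

This section proves the upper bounds in Theorem~\ref{thm:modulus}. The lower bounds are in Appendix~\ref{app:lb}.

\subsection{Tails heavier than subgaussian}

In each class, Markov's inequality provides a constant $r$ as in Lemma~\ref{lem:reduction}. Use $g^2/f\le f$ outside the ball of radius $T\ge1$. Theorem~\ref{thm:universal} then gives
\[
\Regret(H\|G)\lesssim\eps^2L(\log L)^2+T^2\eps^2+\int_{|x|>T}|x|^2f .
\]
For $\calG_\alpha(\sigma)$ with $\alpha<2$, the last term is $O(e^{-cT^\alpha})$, and we take $T=CL^{1/\alpha}$. For $\calP_p(\sigma)$ it is $O(T^{2-p})$, and we take $T=\eps^{-2/p}$. In both cases the total is $O(T^2\eps^2)$, as claimed.

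\subsection{Subgaussian and lighter tails}

Here we use the polynomial method of \cite{CW26}, with two changes. We work with spaces of multivariate polynomials graded by degree, and we apply triangular truncation only to the bounded part of the score. No constant in this subsection depends on $d$.

\begin{lemma}\label{lem:bernstein}
Let $\nu$ be a prior supported on $\{|\theta|\le M\}$ and $w=\varphi^2/f_\nu$. Every polynomial $p$ on $\R^d$ of degree at most $k$, where $k\ge2$, satisfies
\[
\|\nabla p\|_{L_2(w)}\lesssim(\sqrt k+M\log k)\,\|p\|_{L_2(w)}.
\]
\end{lemma}

\begin{proof}
All norms and inner products are those of $L_2(w)$. Let $W_j$ be the space of polynomials of degree at most $j$ that are orthogonal to all polynomials of lower degree. Let $\Pi_j$ be the projection onto $W_j$, applied componentwise to vector fields. We have $\nabla w=-(x+m_\nu)w$. For $p\in W_j$, integration by parts therefore gives $\Pi_i\nabla p=\Pi_i((x+m_\nu)p)$ when $i<j$, while $\Pi_i\nabla p=0$ when $i\ge j$. Also $\Pi_i(xp)=0$ for $i<j-1$. Thus, on polynomials of degree at most $k$,
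\[
\nabla=A+B,\qquad A=\sum_{0\le i<j\le k}\Pi_i\,m_\nu\,\Pi_j,\qquad B=\sum_{j=1}^k\Pi_{j-1}\,x\,\Pi_j .
\]
We bound $A$ by the standard averaging argument \cite{Bha00}. With $U_t=\sum_{j\le k}e^{\mathrm{i}jt}\Pi_j$,
\[
A=\frac1{2\pi}\int_0^{2\pi}U_{-t}\,m_\nu\,U_t\sum_{l=1}^ke^{-\mathrm{i}lt}\,dt .
\]
Since $|m_\nu|\le M$ and the last sum has $L_1$ norm $O(\log k)$, we get $\|A\|\lesssim M\log k$.

For $B$, take $p\in W_j$ of unit norm. The polynomial $x\cdot\nabla p-jp$ has degree less than $j$. Hence
\[
j=\langle xp,\nabla p\rangle=\langle Bp,\Pi_{j-1}\nabla p\rangle=\|Bp\|^2+\langle Bp,m_\nu p\rangle\ge\|Bp\|^2-M\|Bp\|,
\]
so $\|Bp\|\le\sqrt j+M$. The spaces $W_j$ have mutually orthogonal images under $B$, and therefore $\|B\|\le\sqrt k+M$.
\end{proof}

Let $\calD=\nabla+x$, so that $\calD f_\mu(x)=\int\theta\,\varphi(x-\theta)\mu(d\theta)$.

\begin{lemma}\label{lem:compact}
Let $G,H$ be nonzero measures of mass at most one on $\{|\theta|\le M\}$, where $M\ge1$. For every integer $k\ge100M^2$,
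\[
\int\frac{|\calD g|^2}{f}\lesssim(k+M^2\log^2k)\Big(\delta+\Big(\frac{50M^2}{k}\Big)^k\Big).
\]
\end{lemma}

\begin{proof}
By homogeneity we may assume that $\nu=G+H$ has mass one. Translate it to have mean zero. This changes $\calD g$ by at most $M|g|$, which costs $O(M^2\delta)$. The new measure is supported on $\{|\theta|\le2M\}$ and has second moment at most $M^2$. By Jensen's inequality, $w=\varphi^2/f\le e^{M^2/2}\varphi$.

Put $F=g/\varphi=\int e^{\theta\cdot x-|\theta|^2/2}(H-G)(d\theta)$. Then $\delta=\|F\|_{L_2(w)}^2$ and $\int|\calD g|^2/f=\|\nabla F\|^2_{L_2(w)}$. The Hermite component of degree $j$ of $e^{\theta\cdot x-|\theta|^2/2}$ has squared $L_2(\varphi)$ norm $|\theta|^{2j}/j!$, and taking the gradient multiplies this by $j$. If $p$ is the Hermite expansion of $F$ truncated at degree $k$, then
\[
\|F-p\|^2_{L_2(w)}+\|\nabla(F-p)\|^2_{L_2(w)}\le e^{M^2/2}\sum_{j>k}(1+j)\frac{(4M^2)^j}{j!}\le2\Big(\frac{50M^2}k\Big)^k .
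\]
Apply Lemma~\ref{lem:bernstein} to $p$ and use the triangle inequality.
\end{proof}

\begin{lemma}\label{lem:posterior}
Let $2\le\alpha<\infty$ and $G,H\in\calG_\alpha(\sigma)$. Then $\Prob_G(|m_H(Y)|>t)\le Ce^{-ct^\alpha}$ for all $t>0$, with $c,C$ depending only on $\alpha,\sigma$.
\end{lemma}

\begin{proof}
The measure $\tilde H(d\theta)=e^{(|\theta|/\sigma)^\alpha}H(d\theta)$ has mass at most $2$. With $Y=\theta+Z$, Jensen's inequality gives
\[
\Big(\frac{|m_H(Y)|}\sigma\Big)^\alpha\le\log\frac{f_{\tilde H}(Y)}{f_H(Y)}=\log\frac{f_{\tilde H}(\theta+Z)}{\varphi(Z)}+\log\frac{\varphi(Z)}{f_H(\theta+Z)} .
\]
The exponential of the first term has mean at most $2$. By Jensen's inequality again, the second term is at most $Z\cdot(\theta-\bar\theta)+|\theta|^2+\int|\theta'|^2H(d\theta')$, where $\bar\theta$ is the mean of $H$. We can write $Z\cdot(\theta-\bar\theta)=|\theta-\bar\theta|N$ with $N$ a standard normal scalar. So the second term is at most $C(1+|\theta|^2+N^2)$. Both terms thus have exponential upper tails.
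\end{proof}

\begin{proof}[Proof of the upper bounds for $\alpha\ge2$]
Since $\calG_\infty(\sigma)\subset\calG_3(2\sigma)$, we may assume $\alpha<\infty$. Let $M=CL^{1/\alpha}$ with $C$ large. Apply \eqref{eq:identity} with $u=\calD f_H$, $v=\calD f_G$, $a=f_H$ and $b=f_G$:
\[
\Regret(H\|G)\le8\int\frac{|\calD g|^2}f+2\int|m_G+m_H|^2\frac{g^2}{f^2}f_G .
\]
Split the last integral according to whether $|m_G+m_H|\le M$. By Lemma~\ref{lem:posterior}, applied to both $m_G$ and $m_H$, it is $O(M^2\eps^2)$.

Let $G_0,H_0$ be the restrictions of $G,H$ to $\{|\theta|\le M\}$, and let $g_0=f_{H_0}-f_{G_0}$. The discarded part $\nu_1$ of $G+H$ satisfies $\int(1+|\theta|^2)d\nu_1\le\eps^2$. Hence $\hel(f_{G_0},f_{H_0})\le3\eps$, and $\int|\calD(g-g_0)|^2/f\le\eps^2$ by Cauchy--Schwarz. Since $f\ge f_{G_0}+f_{H_0}$, Lemma~\ref{lem:compact} yields
\[
\Regret(H\|G)\lesssim(k+M^2\log^2k)\big(\eps^2+(50M^2/k)^k\big)\qquad(k\ge100M^2).
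\]
For $\alpha=2$, take $k=\lceil C'L\rceil$. For $\alpha>2$, take $k=\lceil C'L/\log L\rceil$; then $k/M^2$ exceeds a positive power of $L$, and $M^2\log^2k\lesssim k$. In both cases $(50M^2/k)^k\le\eps^2$ for large $C'$ and small $\eps$, and the bounds follow.
\end{proof}

\section{Regret of the NPMLE}\label{sec:npmle}

We work in the setting of Theorem~\ref{thm:compound}. Constants depend only on $d$ and $A$, and we may assume that $n$ is large. Let
\[
R=C_0\sqrt{\log n},
\]
where $C_0\ge8A+1$ is large enough that $\Prob(|Z|>R/8)\le n^{-10}$. Write $P_n$ for the empirical distribution of the $y_i$ and $P$ for the distribution with density $f_G$. Since $P=\E P_n$, the signed measure $\Lambda=P_n-P$ is centered. For a prior $H$, we keep the notation $f,g,\delta$ of Section~\ref{sec:universal} and put
\[
v=g/f\in[-1,1],\qquad u=m_H-m_G .
\]

\subsection{A basic inequality}

The first-order conditions for $H=\hat G$ are \cite{Lin83}
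\begin{equation}\label{eq:KKT}
\Gamma(\theta):=\frac1n\sum_{i=1}^n\frac{\varphi(y_i-\theta)}{f_H(y_i)}\le1\quad\text{for all }\theta,\qquad\Gamma=1\quad H\text{-a.e.}
\end{equation}
The inequality comes from differentiating the likelihood toward a point mass, and the equality then follows from $\int\Gamma\,dH=1$. If $\theta$ lies outside the convex hull of the data, projecting it onto the hull strictly increases $\Gamma$. So $\hat G$ is supported on the hull.

For a function $\chi$ of $\theta$, write $\chi_G(y)=\E_G[\chi(\theta)\mid Y=y]$, and define $\chi_H$ likewise.

\begin{lemma}\label{lem:basic}
Let $H=\hat G$, and let $\chi$ be continuous and nonnegative on the support of $G$. Then
\begin{equation}\label{eq:basic}
\int(\chi_H-\chi_G)\,g+\int\chi_G\,\frac{g^2}f\le\Lambda\big(\chi_H-\chi_G+2v\chi_G\big).
\end{equation}
\end{lemma}

\begin{proof}
The equality in \eqref{eq:KKT} gives $P_n\chi_H=\int\chi\Gamma\,dH=\int\chi\,dH=\int\chi_Hf_H$. Thus
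\begin{equation}\label{eq:basic1}
\int\chi_H\,g=\Lambda\chi_H .
\end{equation}
Let $r=f_G/f_H$. The inequality in \eqref{eq:KKT} gives $P_n(r\chi_G)=\int\chi\Gamma\,dG\le P\chi_G$. Also $1-r\le2\frac{1-r}{1+r}=2v$ and $\chi_G\ge0$. Hence
\[
\Lambda\chi_G\le P_n\big((1-r)\chi_G\big)\le2\Lambda(v\chi_G)+2P(v\chi_G)=2\Lambda(v\chi_G)+\int\chi_G\,g-\int\chi_G\frac{g^2}f,
\]
where we used $2f_G=f-g$. Combine this with \eqref{eq:basic1}.
\end{proof}

For $\chi=1$, \eqref{eq:basic} reads $\delta\le2\Lambda v$, which is the familiar basic inequality for convex models \cite{vdG00}. For a concave quadratic $\chi$, the left side contains the regret.

\begin{lemma}\label{lem:energy}
Let $G,H$ be compactly supported and $\chi(\theta)=R^2-|\theta|^2$. Then
\[
\int(\chi_H-\chi_G)\,g=\Regret(H\|G)-\int u\cdot(x+m_G)\,g .
\]
\end{lemma}

\begin{proof}
The Jacobian of $m_G$ is the posterior covariance, so $\chi_G=R^2-\operatorname{div}m_G-|m_G|^2$, and likewise for $H$. Integrating by parts,
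\[
\int(\chi_H-\chi_G)\,g=\int u\cdot\nabla g-\int u\cdot(m_H+m_G)\,g .
\]
Now substitute $\nabla g=uf_G+(m_H-x)g$.
\end{proof}

\subsection{An empirical process bound}

Suppose that $H$ is supported on $\{|\theta|\le R/4\}$. For a multi-index $\beta$, define the normalized posterior moments
\[
M_G^\beta(x)=R^{-|\beta|}\E_G[\theta^\beta\mid Y=x]=R^{-|\beta|}\frac{\calD^\beta f_G(x)}{f_G(x)}\in[-1,1],
\]
and similarly $M_H^\beta$. Call a function \emph{admissible of order $s$} if it is a finite sum of terms $Qv$ and $Q\,(M_H^\beta-M_G^\beta)$ with $|\beta|\le s$. Here each $Q$ is a polynomial in $v$ and the normalized moments, whose form and coefficients do not depend on $n$, $G$ or $H$. Constants below may depend on these polynomials; we will use only finitely many.

For a fixed function $W(\theta,y)$ with $|W(\theta_i,y_i)|\le1$ almost surely, let $\Lambda_W$ be the random signed measure defined on deterministic functions $\Phi$ by
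\[
\Lambda_W\Phi=\frac1n\sum_{i=1}^n\Big(W(\theta_i,y_i)\Phi(y_i)-\E\big[W(\theta_i,y_i)\Phi(y_i)\big]\Big).
\]
In particular $\Lambda_1=\Lambda$.

\begin{lemma}\label{lem:process}
For each $W$ there is a random variable $\xi\ge n^{-1/2}$ with $\E\xi^2\lesssim R^{2d}/n$ such that the following holds. Simultaneously for all priors $H$ supported on $\{|\theta|\le R/4\}$, every admissible $\Phi$ of order $2$ satisfies
\[
|\Lambda_W\Phi|\lesssim\xi\sqrt\delta+\xi^2 .
\]
\end{lemma}

\subsection{Proofs of Theorem~\ref{thm:compound} and Theorem~\ref{thm:minimax}(a)}

\begin{proof}[Proof of Theorem~\ref{thm:compound}]
The event $\{\max_i|y_i|>R/4\}$ has probability at most $n^{-9}$. Since $|m_{\hat G}|\le\max_i|y_i|$, all losses in the theorem are $O(R^2+\max_i|y_i|^2)$. By Cauchy--Schwarz, this event contributes $O(1/n)$ to their expectations. We now work on its complement, where $H=\hat G$ is supported on $\{|\theta|\le R/4\}$. Let $\xi$ be the sum of the variables from Lemma~\ref{lem:process} for $W=1$ and for $W_j=(m_G(y)-\theta)_j/R$, $1\le j\le d$.

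Lemma~\ref{lem:basic} with $\chi=1$ gives $\delta\le2\Lambda v\lesssim\xi\sqrt\delta+\xi^2$. Hence
\begin{equation}\label{eq:delta-xi}
\hel^2(f_H,f_G)\le\delta\lesssim\xi^2,
\end{equation}
and the bound in Lemma~\ref{lem:process} becomes $O(\xi^2)$.

Next take $\chi=R^2-|\theta|^2$. The function $R^{-2}(\chi_H-\chi_G+2v\chi_G)$ is admissible of order $2$, and the second integral in \eqref{eq:basic} is nonnegative. Lemmas~\ref{lem:basic} and~\ref{lem:energy} give
\[
\Regret(H\|G)\le CR^2\xi^2+\int|u|\,|x+m_G|\,|g| .
\]
The region $|x|>R$ contributes $O(1/n)$ to the integral. On $|x|\le R$, use $|u|\le R$, $|x+m_G|\le2R$ and $|g|\le2\sqrt{f_G}\,|h|+h^2$, where $h=\sqrt{f_H}-\sqrt{f_G}$. By Cauchy--Schwarz, this region contributes at most $4R\sqrt{\delta\,\Regret(H\|G)}+2R^2\delta$. Together with \eqref{eq:delta-xi}, this shows that
\begin{equation}\label{eq:regret-xi}
\Regret(H\|G)\lesssim R^2\xi^2 .
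\end{equation}

Finally, $\E_G[\Phi(Y)(m_G(Y)-\theta)]=0$ for every deterministic bounded $\Phi$. Expanding the square therefore gives
\[
\frac1n\sum_{i=1}^n\Big(|m_H(y_i)-\theta_i|^2-|m_G(y_i)-\theta_i|^2\Big)=\Regret(H\|G)+\Lambda|u|^2+2R\sum_{j=1}^d\Lambda_{W_j}u_j .
\]
The functions $|u|^2/R^2$ and $u_j/R$ are admissible of order $2$, so the right side is $O(R^2\xi^2)$. Also $\frac1n\sum_i\E|m_G(y_i)-\theta_i|^2=\mmse(G)$. Take expectations here and in \eqref{eq:delta-xi} and \eqref{eq:regret-xi}, and use $\E\xi^2\lesssim(\log n)^d/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:minimax}(a)]
Let $A=4\sigma$ and $K=\{|\theta|\le A\sqrt{\log n}\}$. Then $\eta:=G(K^c)\le2n^{-16}$. Let $G'$ be $G$ conditioned on $K$. The event that some $\theta_i$ lies outside $K$ has probability at most $n\eta$. As above, it contributes $O(1/n)$ to both expected losses. Conditionally on its complement, the sample comes from the model with prior $G'$, to which Theorem~\ref{thm:compound} applies.

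It remains to compare the two priors. We have $\mmse(G)\ge(1-\eta)\mmse(G')\ge\mmse(G')-d\eta$, which settles the in-sample bound. Writing regret as risk minus Bayes risk also gives
\[
\Regret(\hat G\|G)\le\Regret(\hat G\|G')+d\eta+2\eta\max_i|y_i|^2+2\int_{K^c}|\theta|^2dG .
\]
The last three terms have expectation $O(1/n)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:process}}

Let $K=\{|x|\le R/2\}$ and $s=d+2$. For $S\subset\{1,\dots,d\}$, put $\Phi_S=R^{-|S|}\prod_{i\in S}\partial_i\Phi$.

\paragraph{Step 1: pointwise bounds.}
With $e_i$ the $i$th coordinate vector, direct differentiation gives
\[
R^{-1}\partial_iM_G^\beta=M_G^{\beta+e_i}-M_G^\beta M_G^{e_i},\qquad
R^{-1}\partial_iv=\tfrac12(1-v^2)(M_H^{e_i}-M_G^{e_i}),
\]
and the first formula also holds for $H$. Hence $R^{-1}\partial_i$ preserves admissibility and raises the order by at most one. So each $\Phi_S$ is admissible of order $s$. In particular, $|\Phi_S|\lesssim1$ on $\R^d$.

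Fix a finite set $\calE$ of unit vectors such that every partial derivative of order $j\le s$ is a linear combination of the directional derivatives $\partial_e^j$, $e\in\calE$. For $x\in K$, $|\theta|\le R/4$ and $|t|\le R$, we have $\varphi(x+te-\theta)\le e^{R^2}\varphi(x-\theta)$. Thus \eqref{eq:regular} holds at $x$ along every line. Let $\lambda_e$ be the function \eqref{eq:lambda} in direction $e$, and let $\calM_e$ be the maximal operator in that direction. Define
\[
\lambda=\max_{e\in\calE}\lambda_e,\qquad U=\sum_{e\in\calE}\calM_e\big(|g|/\sqrt f\big)+e^{-R^2}\sqrt f .
\]
Then $\|U\|_2\lesssim\sqrt\delta+n^{-1/2}$. Lemma~\ref{lem:pointwise} gives $|\partial^\beta g|\lesssim\lambda^{|\beta|}U\sqrt f$ on $K$ for $|\beta|\le s$. Since $|x|\le R\le\lambda$ there, the same bound holds for $\calD^\beta g$. By \eqref{eq:identity},
\[
M_H^\beta-M_G^\beta=\frac{2\calD^\beta g}{R^{|\beta|}f}-(M_H^\beta+M_G^\beta)\,v .
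\]
As $|v|\lesssim U/\sqrt f$ and $f\ge f_G$, we conclude that
\begin{equation}\label{eq:Phi}
|\Phi_S|\lesssim(\lambda/R)^s\,U/\sqrt{f_G}\qquad\text{on }K.
\end{equation}

\paragraph{Step 2: the local frequency is $O(R)$ on average.}
Fix $e\in\calE$ and $x'\perp e$, and let $\psi(r)=e\cdot m_{(G+H)/2}(x'+re)$. This is the derivative of the convex function $\log f(x'+re)+r^2/2$, so it is nondecreasing. Also $|\psi|\le R$. It follows that
\[
0\le\lambda_e(x'+re)-R\le\int_0^R\big(\psi(r+t)-\psi(r-t)\big)\frac{dt}t .
\]
As a function of $r$, the increment $\psi(r+t)-\psi(r-t)$ takes values in $[0,2R]$ and has integral at most $4Rt$. Its $L_p$ norm is therefore at most $2R(2t)^{1/p}$. By Minkowski's inequality, the $L_p$ norm of $\lambda_e-R$ along the line is at most $2pR(2R)^{1/p}$. Take $p=4s$ and integrate over the lines that meet $K$. Uniformly in $H$, we obtain
\begin{equation}\label{eq:lambda-avg}
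\int_K(\lambda/R)^{4s}\lesssim R^d .
\end{equation}

\paragraph{Step 3: smoothing the noise.}
For a smooth function $\phi$ on $[0,1]$, we have $\phi(0)=\int_0^1(\phi(t)+(t-1)\phi'(t))\,dt$. Apply this in each coordinate at scale $1/R$. With $\kappa_S(t)=1\{t\in[0,1]^d\}\prod_{i\in S}(t_i-1)$, it gives $\Phi(y)=\sum_S\int R^d\kappa_S(R(x-y))\Phi_S(x)\,dx$. Hence
\begin{equation}\label{eq:representation}
\Lambda_W\Phi=\sum_S\int\eta_S\,\Phi_S,\qquad\eta_S(x):=\Lambda_W\big[R^d\kappa_S(R(x-\cdot))\big].
\end{equation}
The random functions $\eta_S$ do not depend on $H$.

Let $\pi(x)=P(x-[0,1/R]^d)$. The variable $\eta_S(x)$ is a centered average of $n$ independent terms bounded by $R^d$, and their probabilities of being nonzero sum to at most $n\pi(x)$. Therefore
\[
\E|\eta_S(x)|\le2R^d\pi(x),\qquad\E\,\eta_S(x)^4\lesssim R^{4d}\Big(\frac{\pi(x)^2}{n^2}+\frac{\pi(x)}{n^3}\Big).
\]
For $x\in K$ we have $R^d\pi(x)\lesssim f_G(x)$, because $|\nabla\log f_G|\le R$ on the cube in question. Define
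\[
\Omega=\{x\in K:f_G(x)\ge R^d/n\},\qquad
\xi_1=R^{d/4}\sum_S\Big\|\frac{\eta_S}{\sqrt{f_G}}\Big\|_{L_4(\Omega)},\qquad
\xi_2=\sum_S\int_{\Omega^c}|\eta_S| .
\]
On $\Omega$ we have $\E\eta_S^4\lesssim R^{2d}f_G^2/n^2$. Since $K$ has volume $O(R^d)$, this gives $\E\xi_1^4\lesssim R^{4d}/n^2$. Moreover,
\[
\E\xi_2\lesssim\int_{K\setminus\Omega}f_G+P\big(|y|>R/2-\sqrt d/R\big)\lesssim R^{2d}/n .
\]

In \eqref{eq:representation}, use $|\Phi_S|\lesssim1$ on $\Omega^c$. On $\Omega$, use \eqref{eq:Phi}, \eqref{eq:lambda-avg} and H\"older's inequality with exponents $4,4,2$. The result is
\[
|\Lambda_W\Phi|\lesssim\xi_1\big(\sqrt\delta+n^{-1/2}\big)+\xi_2 .
\]
The lemma follows with $\xi=\xi_1+\sqrt{\xi_2}+n^{-1/2}$. \qed

\appendix

\section{Lower bounds in Theorem~\ref{thm:modulus}}\label{app:lb}

It suffices to treat $d=1$, since placing both priors on a coordinate axis of $\R^d$ changes neither the regret nor the Hellinger distance. In this appendix $\delta_b$ is the point mass at $b$. We first show how to turn a signed perturbation into a pair of priors.

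\begin{lemma}\label{lem:realize}
Let $\nu$ be a prior on $\R$, $\mu=\mu_+-\mu_-$ a finite signed measure, $I$ an interval and $K\ge1$. Put $u_\pm=f_{\mu_\pm}/f_\nu$, $u=u_+-u_-$ and $a_\pm=\mu_\pm(\R)$. Assume that $\int u^2f_\nu\le1$, that $a_\pm\le K$, and that $u_\pm\le K$ and $|u_\pm'|\le K$ on $I$. For $\eps\le1/(4K^2)$, the priors
\[
G=(1-\eps a_+)\nu+\eps\mu_+,\qquad H=(1-\eps a_-)\nu+\eps\mu_-
\]
satisfy $\hel(f_G,f_H)\le\eps$ and
\[
\int_I(m_G-m_H)^2f_G\ge\frac{\eps^2}4\Big(\int_I(u')^2f_\nu-2\Big).
\]
\end{lemma}

\begin{proof}
We have $f_G,f_H\ge f_\nu/2$ and $f_G-f_H=\eps(u-\int uf_\nu)f_\nu$, which gives the Hellinger bound. Next,
\[
m_G-m_H=\frac{\eps u_+'}{1+\eps(u_+-a_+)}-\frac{\eps u_-'}{1+\eps(u_--a_-)} .
\]
On $I$ this differs from $\eps u'$ by at most $4\eps^2K^2\le\eps$. Hence its square is at least $\eps^2((u')^2/2-1)$.
\end{proof}

\subsection{The subgaussian case}

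Constants here depend only on $\sigma$. Let $b$ be large, $\kappa=2+2/\sigma^2$ and $x_0=\kappa b$. Take
\[
\nu=(1-\eta)\delta_0+\eta\delta_{2b},\qquad\frac\eta{1-\eta}=e^{-2(\kappa-1)b^2}.
\]
The two components of $f_\nu$ cross at $x_0$, and
\begin{equation}\label{eq:corner}
f_\nu(x_0+t)=f_\nu(x_0)\,e^{-(\kappa-1)bt-t^2/2}\cosh(bt).
\end{equation}

We need an exponential sum whose modulus is about $\sqrt{\cosh(bt)}$ and whose phase turns quickly near $t=0$. We obtain it from the product formula $\cosh z=\prod_{j\ge1}\big(1+\frac{z^2}{\pi^2(j-1/2)^2}\big)$. Let
\[
F(t)=\prod_{j=1}^k\big(1+\mathrm{i}c_j\sinh(t/b)\big),\qquad c_j=\frac{b^2}{\pi(j-1/2)},\qquad k=\lfloor b^2/4\rfloor .
\]
For large $b$, this function has the following three properties.

\emph{(i) $|F(t)|^2\le2e^{t^2/5}\cosh(bt)$ for all $t$.} For $|t|\le b$, the product formula gives
\[
\log|F(t)|^2\le b^2\sinh(|t|/b)\le b|t|+t^2/5 .
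\]
For $t\ge b$, the derivative of the even function $\log|F|^2$ is at most $(2k/b)\coth1\le b$. So the bound $b|t|+t^2/5$ holds for all $t$.

\emph{(ii) $|F(t)|^2\ge e^{-1}\cosh(bt)$ for $|t|\le1$.} Indeed, $|b^2\sinh(t/b)|\ge b|t|$. The factors with $j>k$ in the product for $\cosh(bt)$ multiply to at most $\exp(b^2/(\pi^2k))\le e$.

\emph{(iii) $\operatorname{Im}(F'/F)\gtrsim b\log b$ for $|t|\le1$.} For $j\ge b+1$ we have $c_j|\sinh(t/b)|\le1$, and so
\[
\operatorname{Im}\frac{F'(t)}{F(t)}=\frac1b\sum_{j=1}^k\frac{c_j\cosh(t/b)}{1+c_j^2\sinh^2(t/b)}\ge\sum_{b+1\le j\le k}\frac b{2\pi j}\gtrsim b\log b .
\]

Let $p$ be one of $\frac13\operatorname{Re}F$ and $\frac13\operatorname{Im}F$. It is a real linear combination of the functions $e^{lt/b}$, $|l|\le k$. The absolute values of its coefficients sum to at most $\prod_j(1+c_j)\le\binom{k+\lceil b^2\rceil}{k}\le e^{Cb^2}$. Completing the square in each term shows that
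\[
f_\mu(x_0+t)=\sqrt{f_\nu(x_0)}\;e^{-(\kappa-1)bt/2-t^2/2}\,p(t)
\]
for a signed measure $\mu$ supported on $[0,2\kappa b]$ with total variation at most $e^{Cb^2}$. By \eqref{eq:corner}, the function $u=f_\mu/f_\nu$ satisfies, at $x_0+t$,
\[
u^2f_\nu=\frac{p^2\,e^{-t^2/2}}{\cosh(bt)},\qquad
(u')^2f_\nu=\frac{(p'+\psi p)^2\,e^{-t^2/2}}{\cosh(bt)},\qquad
\psi(t)=\frac{(\kappa-1)b}2-b\tanh(bt).
\]
By (i), $\int u^2f_\nu\le\frac29\int e^{-3t^2/10}dt\le1$. Since $\psi$ is real, $|F'+\psi F|\ge|F|\operatorname{Im}(F'/F)$. By (ii) and (iii), one of the two choices of $p$ therefore gives
\[
\int_I(u')^2f_\nu\gtrsim b^2(\log b)^2,\qquad I=[x_0-1,x_0+1].
\]

On $I$ we have $f_\nu\ge e^{-Cb^2}$ and $|f_\nu'/f_\nu|\le Cb$. So the hypotheses of Lemma~\ref{lem:realize} hold with $K=e^{C'b^2}$. Choose $b=c\sqrt L$ with $c$ so small that, for all small $\eps$,
\[
\eps\le1/(4K^2),\qquad\eps Ke^{4\kappa^2b^2/\sigma^2}\le1/2,\qquad f_\nu\ge2\eps\ \text{ on }I .
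\]
The choice of $\kappa$ ensures $\eta e^{4b^2/\sigma^2}\le1/2$. Hence $G,H\in\calG_2(\sigma)$, and Lemma~\ref{lem:realize} gives
\[
\Regret(H\|G)\gtrsim\eps^2L(\log L)^2 .
\]
Since $f_G,f_H\ge\eps$ on $I$, the same lower bound holds for $\Regret_\rho$ whenever $\rho\le\eps$. Taking $\rho=\eps$ in Lemma~\ref{lem:reduction} shows that it also holds for $\Delta$. This proves the optimality claims made after Theorem~\ref{thm:universal}.

\subsection{The other classes}

For $2<\alpha\le\infty$, we use a variant of the moment-matching construction in \cite[Appendix A]{CW26}. Let $\nu=\delta_0$, $h=\min\{\sigma,1\}/k$ and $\mu_0=\sum_{j=0}^k(-1)^{k-j}\binom kj\delta_{jh}$. The moments of $\mu_0$ of order below $k$ vanish, and its $k$th moment is $k!h^k$. Thus the Hermite expansion of $u_0=f_{\mu_0}/\varphi$ begins at degree $k$. In $L_2(\varphi)$ this gives $\|u_0\|\ge h^k$ and $\|u_0'\|^2\ge k\|u_0\|^2$.

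Let $\mu=\mu_0/\|u_0\|$. Then $u_\pm(x)$ and $|u_\pm'(x)|$ are at most $(2/h)^ke^{|x|}$. So Lemma~\ref{lem:realize} applies with $I=[-k,k]$ and $K=e^{O(k\log k)}$, and $\int_I(u')^2\varphi\ge k-1$ for large $k$. Taking $k=\lfloor cL/\log L\rfloor$ yields a regret of order at least $\eps^2L/\log L$. Both priors are supported on $[0,\sigma]$ and have mass at least $3/4$ at zero, so they lie in $\calG_\alpha(\sigma)$.

For the remaining classes, take $H=\delta_0$ and $G=(1-\eta)\delta_0+\eta\delta_b$ with $\eta=\eps^2/2$. Then $\hel^2(f_G,f_H)\le2\eta=\eps^2$. Choose $b=\sigma(\log(1/\eta))^{1/\alpha}$ for $\calG_\alpha(\sigma)$ with $\alpha<2$, and $b=\sigma\eta^{-1/p}$ for $\calP_p(\sigma)$. In both cases $G$ belongs to the class, and $\eta e^{b^2/2}\ge1$ for small $\eps$. It follows that $m_G\ge b/2$ on $[b,\infty)$, a set of probability at least $\eta/2$ under $f_G$. Thus $\Regret(H\|G)\ge\eta b^2/8$, which has the required order. \qed

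\section{Proof of Theorem~\ref{thm:minimax}(b)}\label{app:minimax}

We perturb a Gaussian prior by Hermite polynomials, following the approach of \cite{PW21} and \cite{KG22}. Let $\gamma=N(0,\tau^2I_d)$, with $\tau$ so small that $\E_\gamma e^{|\theta|^2/\sigma^2}\le4/3$. Let $h_\beta$ be the orthonormal Hermite polynomials on $\R^d$, and put $s=\sqrt{1+\tau^2}$. Mehler's formula gives
\[
\E_\gamma[h_\beta(\theta/\tau)\mid Y=y]=(\tau/s)^{|\beta|}h_\beta(y/s).
\]
Let $k=\lfloor c_0\log n\rfloor$, $J=\{\beta:k\le|\beta|\le2k\}$ and $N=|J|\asymp k^d$. For $z\in\{0,1\}^J$ and a small constant $\kappa\in(0,1)$, define
\[
r_z(\theta)=\frac\kappa{\sqrt n}\sum_{\beta\in J}z_\beta(s/\tau)^{|\beta|}h_\beta(\theta/\tau),\qquad
u_z(y)=\E_\gamma[r_z\mid Y=y]=\frac\kappa{\sqrt n}\sum_{\beta\in J}z_\beta h_\beta(y/s).
\]
By Gaussian hypercontractivity, $\|r_z\|_{L_4(\gamma)}\le3^k\|r_z\|_{L_2(\gamma)}$. This is at most $n^{-0.45}$ if $c_0$ is small.

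Let $\tilde r_z$ be $r_z1\{|r_z|\le n^{-1/4}\}$ minus its mean under $\gamma$. Then
\[
|\tilde r_z|\le2n^{-1/4},\qquad\|\tilde r_z-r_z\|_{L_2(\gamma)}\le n^{1/4}\|r_z\|_{L_4(\gamma)}^2\le n^{-0.65}.
\]
For large $n$, the prior $G_z=(1+\tilde r_z)\gamma$ lies between $\frac12\gamma$ and $\frac32\gamma$, so it belongs to $\calG_2(\sigma)$. Its marginal density is $(1+\tilde u_z)f_\gamma$, where $\tilde u_z=\E_\gamma[\tilde r_z\mid Y]$.

From now on, norms are in $L_2(f_\gamma)$. We have $\nabla\E_\gamma[r\mid Y]=\operatorname{Cov}_\gamma(r,\theta\mid Y)$, and the posterior covariance of $\theta$ is at most $I_d$. Hence both $\|\tilde u_z-u_z\|$ and $\|\nabla\tilde u_z-\nabla u_z\|$ are at most $n^{-0.65}$. Since $m_{G_z}=m_\gamma+\nabla\tilde u_z/(1+\tilde u_z)$ and $\|\nabla u_z\|^2\le2kN/n$, we get
\[
\|m_{G_z}-m_\gamma-\nabla u_z\|=o(n^{-1/2})\qquad\text{uniformly in }z.
\]

The gradients of the functions $h_\beta(y/s)$ are orthogonal, with squared norms $|\beta|/s^2$. By the Varshamov--Gilbert bound \cite[Lemma 2.9]{Tsy09}, there is a set $\mathcal Z\subset\{0,1\}^J$ of size at least $2^{N/8}$ whose pairwise Hamming distances are at least $N/8$. For distinct $z,z'\in\mathcal Z$, it follows that
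\[
\|m_{G_z}-m_{G_{z'}}\|^2\gtrsim\kappa^2kN/n .
\]
On the other hand, $\mathrm{KL}(f_{G_z}^{\otimes n}\|f_\gamma^{\otimes n})\le n\|\tilde u_z\|^2\le2\kappa^2N+o(1)$. For small $\kappa$, Fano's inequality shows that any test for $z$, drawn uniformly from $\mathcal Z$, errs with probability at least $1/2$. Since $f_{G_z}\ge f_\gamma/2$, every $\tilde m$ satisfies
\[
\frac1{|\mathcal Z|}\sum_{z\in\mathcal Z}\E_{G_z}\int|\tilde m-m_{G_z}|^2f_{G_z}\gtrsim\frac{kN}n\asymp\frac{(\log n)^{d+1}}n .
\]
This is the first claim.

For the second, note that $\E|\tilde\theta_i-\theta_i|^2-\mmse(G)=\E|\tilde\theta_i-m_G(y_i)|^2$. Viewed as a function of $y_i$, the estimator $\tilde\theta_i$ is a rule trained on the other $n-1$ observations. The last display therefore applies to it for each $i$, and we average over $i$. \qed

\begin{thebibliography}{vdG00}

\bibitem[Bha00]{Bha00}
R.~Bhatia. Pinching, trimming, truncating, and averaging of matrices. \emph{Amer. Math. Monthly}, 107:602--608, 2000.

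\bibitem[CW26]{CW26}
J.~Chen and Y.~Wu. Sharp regret--Hellinger bounds and optimal rates for Gaussian empirical Bayes via polynomial approximation. arXiv:2605.02070, 2026.

\bibitem[HM26]{HM26}
S.~Hundrieser and T.~Manole. Minimax optimality of the NPMLE for Gaussian mixtures in Hellinger distance. arXiv:2610.30109, 2026.

\bibitem[JZ09]{JZ09}
W.~Jiang and C.-H.~Zhang. General maximum likelihood empirical Bayes estimation of normal means. \emph{Ann. Statist.}, 37:1647--1684, 2009.

\bibitem[KG22]{KG22}
A.~K.~H.~Kim and A.~Guntuboyina. Minimax bounds for estimating multivariate Gaussian location mixtures. \emph{Electron. J. Stat.}, 16:1461--1484, 2022.

\bibitem[KW56]{KW56}
J.~Kiefer and J.~Wolfowitz. Consistency of the maximum likelihood estimator in the presence of infinitely many incidental parameters. \emph{Ann. Math. Statist.}, 27:887--906, 1956.

\bibitem[Lin83]{Lin83}
B.~G.~Lindsay. The geometry of mixture likelihoods: a general theory. \emph{Ann. Statist.}, 11:86--94, 1983.

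\bibitem[LL01]{LL01}
E.~Levin and D.~S.~Lubinsky. \emph{Orthogonal Polynomials for Exponential Weights}. Springer, 2001.

\bibitem[LM26]{LM26}
J.~Lee and C.~Ma. Dimension-free comparison inequalities between $f$-divergences for Gaussian location mixtures. arXiv:2610.25070, 2026.

\bibitem[NT86]{NT86}
P.~Nevai and V.~Totik. Weighted polynomial inequalities. \emph{Constr. Approx.}, 2:113--127, 1986.

\bibitem[PW21]{PW21}
Y.~Polyanskiy and Y.~Wu. Sharp regret bounds for empirical Bayes and compound decision problems. arXiv:2109.03943, 2021.

\bibitem[Rob56]{Rob56}
H.~Robbins. An empirical Bayes approach to statistics. In \emph{Proc. Third Berkeley Symp. Math. Statist. Probab.}, volume~1, pages 157--163, 1956.

\bibitem[SG20]{SG20}
S.~Saha and A.~Guntuboyina. On the nonparametric maximum likelihood estimator for Gaussian location mixture densities with application to Gaussian denoising. \emph{Ann. Statist.}, 48:738--762, 2020.

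\bibitem[Tsy09]{Tsy09}
A.~B.~Tsybakov. \emph{Introduction to Nonparametric Estimation}. Springer, 2009.

\bibitem[vdG00]{vdG00}
S.~van de Geer. \emph{Empirical Processes in M-Estimation}. Cambridge University Press, 2000.

\bibitem[WL26]{WL26}
X.~Wang and Z.~Li. Sharp Hellinger risk of the multivariate Gaussian NPMLE. arXiv:2611.31728, 2026.

\end{thebibliography}

\end{document}
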